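# Exponential mixing and entropy for continuity equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which time-periodic incompressible flows mix exponentially, which data they mix, and at what rate. For smooth velocity fields, some datum is mixed exponentially if and only if the flow has positive entropy. The closure of the set of such data is the orthogonal complement of the Pinsker factor, and the supremum of the rates is a Lyapunov exponent. These results follow from a limit law for the frequencies of an arbitrary $L^2$ solution. For rough fields we show that entropy still forces an averaged mixing scale to decay exponentially at most times. As an application, one smooth time-periodic field on the two-torus mixes every set of half area exponentially, in both the functional and the geometric sense, after an arbitrarily small change of the set.

## Introduction

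Let $u$ be a divergence-free velocity field on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, $d\ge2$, with period $1$ in time. Steady fields are included. We denote by $\rho_t$ the solution of

$$\partial_t\rho_t+\operatorname{div}(u\rho_t)=0,\qquad \rho_0=\rho\in L^2(\mathbb T^d).\tag{1}$$

Thus $\rho_t=\rho\circ\Phi_t^{-1}$, where $\Phi_t$ is the flow of $u$. We write $f=\Phi_1$ for the period map and $\|\cdot\|$ for the $L^2$ norm.

We use the two mixing scales considered by Alberti, Crippa and Mazzucato [1].

**Definition 1.** The *functional mixing scale* is $\|\rho_t\|_{\dot H^{-1}}$, taken to be $+\infty$ if $\rho$ has nonzero average. The *mixing rate* of $\rho$ is
$$\gamma(\rho)=\liminf_{t\to\infty}-\tfrac1t\log\|\rho_t\|_{\dot H^{-1}}.$$

**Definition 2.** Let $\rho$ take the values $\pm1$, and fix $0<\kappa<1/2$. The *geometric mixing scale* is the infimum of the radii $r$ such that $\{\rho_t=1\}$ fills between $\kappa$ and $1-\kappa$ of every ball of radius $r$.

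We also need an averaged version of the second notion, which makes sense for all data. Let $\mathcal Q_j$ be the partition into dyadic cubes of side $2^{-j}$, and let $A_j$ be the operator of averaging on these cubes.

**Definition 3.** If $\rho$ has zero average, its *mean mixing scale* with accuracy $\delta>0$ is
$$\varepsilon_\delta(t)=\inf\{2^{-j}:\|A_j\rho_t\|\le\delta\}.$$

The earlier work closest to ours falls into four groups.

- **(a)** If $u$ is bounded in $W^{1,p}$ with $p>1$, mixing is at most exponential [9, 15, 19, 24]. Bou-Rabee and Cooperman [6] recently showed that this fails for general time-dependent fields when $p=1$.
- **(b)** The exponential rate is attained by fields designed for the given datum [1, 27].
- **(c)** Some special fields mix all regular data exponentially. Examples include time-periodic fields of at most Lipschitz regularity [10, 11], random fields [4, 5], and a smooth steady field on $\mathbb T^3$ [16].
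- **(d)** For general flows, spectral conditions give mixing in time average but no rate [8]. Bruè, Colombo and Johansson [7] bound asymptotic mixing rates of time-periodic Sobolev flows from above by Lyapunov exponents.

In this note we give a general criterion for the exponential rate to be attained. We first show, with no use of regularity, that every datum orthogonal to the Pinsker factor is mixed at scale $r$ outside a set of times of length $O(\log(1/r))$ (Theorem 4).

Our main result, Theorem 9, concerns smooth fields. There is a bounded self-adjoint operator $\Lambda\ge0$ on $L^2$ such that, for every datum, the distribution of $t^{-1}\log|k|$ over the Fourier modes of $\rho_t$ converges to the spectral measure of $\rho$ for $\Lambda$. The kernel of $\Lambda$ is the Pinsker factor, and its spectral subspaces are the closures of the sets $\{\gamma>\chi\}$. Section 4 treats data with two values and gives the planar example.

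We do **not** settle whether a smooth time-periodic field on $\mathbb T^2$ can have $\gamma(\rho)>0$ for every smooth datum of zero average. Our example gives exponential decay of the mean scale for all such data, and of the other two scales for a dense set of data.

Several ideas are borrowed. The use of vanishing conditional expectations along stable sets is classical in the theory of Rokhlin and Sinai [23]. The relation between stable manifolds and the Pinsker factor is due to Pesin [22] and to Ledrappier and Young [18]. Logarithmic Fourier multipliers were applied to mixing by Léger [19]. Following frequencies by the cotangent dynamics is the microlocal approach of, for instance, [12].

## 1. An entropy estimate for rough velocity fields

In this section we use only that the maps $\Phi_t$ are invertible, preserve Lebesgue measure, depend measurably on $t$, and satisfy $\Phi_{n+s}=\Phi_s\circ f^n$. By [2], this covers every periodic divergence-free $u\in L^1((0,1);BV)$.

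All $\sigma$-algebras are taken modulo null sets. The *Pinsker $\sigma$-algebra* $\Pi$ is the largest invariant $\sigma$-algebra on which $f$ has zero entropy. It contains all invariant sets. The map $f$ has positive entropy exactly when $L^2(\Pi)\ne L^2$, and it has the *Kolmogorov property* when $\Pi$ is trivial.

For a partition $\alpha$, put $\alpha_m^n=\bigvee_{i=m}^nf^{-i}\alpha$. We use two results of Rokhlin and Sinai (see [23]).

- **(R1)** If $\alpha$ is finite, then $\bigcap_m\alpha_m^\infty\subset\Pi$.
- **(R2)** If $f^{-1}\mathcal G\subset\mathcal G$ and $\bigvee_nf^n\mathcal G$ is the full $\sigma$-algebra, then $\Pi\subset\bigcap_nf^{-n}\mathcal G$.

**Theorem 4.** *Let $\mathbb E[\rho|\Pi]=0$ and $\delta>0$. There is a constant $C$ such that, for every $j\ge1$,*
$$\big|\{t\ge0:\|A_j\rho_t\|>\delta\}\big|\le Cj.\tag{2}$$
*In particular, for every $\eta>0$ there is $c>0$ such that $\varepsilon_\delta(t)\le e^{-ct}$ outside a set of times of upper density at most $\eta$.*

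*Proof.* Choose a simple function $g$, measurable for a finite partition $\alpha$, with $\|\rho-g\|\le\delta/4$. By (R1) and reverse martingale convergence, there is $m\ge1$ with $\|\mathbb E[g|\alpha_m^\infty]\|\le\delta/2$.

Fix $s\in[0,1)$ and let $\mathcal Q=\Phi_s^{-1}\mathcal Q_j$. This partition has Shannon entropy $H(\mathcal Q)=dj\log2$. Let $I_n$ be the mutual information of $\alpha_0^{m-1}$ and $f^{-n}\mathcal Q$, conditional on $\alpha_m^\infty$. Since $f$ preserves measure,
$$I_n=H(f^{-n}\mathcal Q|\alpha_m^\infty)-H(f^{-n}\mathcal Q|\alpha_0^\infty)=H(\mathcal Q|\alpha_{m-n}^\infty)-H(\mathcal Q|\alpha_{-n}^\infty).$$
The sum over $n$ telescopes, so
$$\sum_{n\ge0}I_n\le mdj\log2.\tag{3}$$

Pinsker's inequality bounds the squared $\ell^1$ distance of two probability vectors by twice their relative entropy. Applied to the conditional laws of $\alpha_0^{m-1}$, it gives
$$\big\|\mathbb E[g|\alpha_m^\infty\vee f^{-n}\mathcal Q]-\mathbb E[g|\alpha_m^\infty]\big\|^2\le2\|g\|_\infty^2I_n.$$
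Therefore
$$\|A_j\rho_{n+s}\|=\|\mathbb E[\rho|f^{-n}\mathcal Q]\|\le\tfrac34\delta+\|g\|_\infty\sqrt{2I_n}.$$
By (3), the left side exceeds $\delta$ for at most $32\delta^{-2}\|g\|_\infty^2\,mdj\log2$ values of $n$. Integrating in $s$ gives (2). For the last assertion, apply (2) on $[0,T]$ with $j=\lceil cT/\log2\rceil$. ∎

Let $P_R$ be the Fourier projection onto $\{|2\pi k|\le R\}$. We pass between cubes and frequencies with the operator bounds
$$\|(I-A_j)P_R\|\le C2^{-j}R,\qquad\|A_j(I-P_R)\|\le C(2^j/R)^{1/2}.\tag{4}$$
The first follows from the Poincaré inequality on each cube. The second follows by duality, because $\|v(\cdot+h)-v\|^2\le C2^j|h|\,\|v\|^2$ whenever $v=A_jv$.

**Remark 5.** If $u$ is bounded in $W^{1,p}$ with $p>1$, the logarithmic moment $\sum_{k\neq0}\log|k|\,|\hat\rho_t(k)|^2$ grows at most linearly for smooth data [19]. By approximation and (4), every datum of zero average satisfies $\varepsilon_\delta(t)\ge e^{-Ct}$ for large $t$, provided $\delta<\|\rho\|$. So the order $j$ in (2) is optimal, and every Sobolev flow of positive entropy saturates the exponential bound for the mean scale.

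## 2. Two estimates for smooth velocity fields

From now on $u$ is smooth. We first construct data that are mixed at a prescribed rate. We then show that everything orthogonal to these data stays at lower frequencies.

For $\chi>0$ put $j_\chi(n)=\lfloor\chi n/\log2\rfloor$ and
$$\mathcal F_N^\chi=\bigvee_{n\ge N}f^{-n}\mathcal Q_{j_\chi(n)},\qquad\mathcal T^\chi=\bigcap_N\mathcal F_N^\chi.$$
Thus $\mathcal F_N^\chi$ records the position of a particle at each time $n\ge N$, with precision about $e^{-\chi n}$. For $\chi\ge0$ define
$$\mathcal B_\chi=\bigcap_{\chi'>\chi}\mathcal T^{\chi'},\qquad E_\chi=\mathbb E[\,\cdot\,|\mathcal B_\chi].$$
Let $\mathcal B_\infty$ be the full $\sigma$-algebra.

The projections $E_\chi$ are increasing and right-continuous in $\chi$. If $\chi'>\chi$, then $j_\chi(n\pm1)\le j_{\chi'}(n)$ for large $n$, and so $f^{\pm1}\mathcal T^\chi\subset\mathcal T^{\chi'}$. Hence every $\mathcal B_\chi$ is invariant.

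**Lemma 6.** *If $\chi>0$ and $\mathbb E[\rho|\mathcal F_N^\chi]=0$, then $\|\rho_t\|_{\dot H^{-1}}\le Ce^{-\chi t}\|\rho\|$ for $t\ge N$. For every $\chi\ge0$, each element of $\ker E_\chi$ is an $L^2$ limit of data with $\gamma>\chi$.*

*Proof.* For $n\ge N$ we have $A_{j_\chi(n)}\rho_n=0$. Hence, for $s\in[0,1]$ and smooth $\psi$,
$$|\langle\rho_{n+s},\psi\rangle|=|\langle\rho_n,(I-A_{j_\chi(n)})(\psi\circ\Phi_s)\rangle|\le Ce^{-\chi n}\|\rho\|\,\|\nabla\psi\|.$$
If $E_\chi\rho=0$, then $\rho-\mathbb E[\rho|\mathcal F_N^{\chi'}]$ tends to $\rho$ as $N\to\infty$ and then $\chi'\downarrow\chi$. ∎

The second estimate requires stable manifolds. Let $S_\chi(x)$ be the sum of the Oseledets spaces at $x$ with Lyapunov exponent less than $-\chi$, and put $S_\infty(x)=\{0\}$.

By a *box of rate $\chi$* we mean a Borel injection $\Psi:B\times W\to\mathbb T^d$, where $B\subset\mathbb R^k$ is an open ball and $W\subset\mathbb R^{d-k}$ is a bounded Borel set, with the following properties for some constant $C$:

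- $\Psi(s,w)$ is $C^1$ in $s$, and $|\partial_s\Psi|\le C$;
- every *plaque* $V_w=\Psi(B\times\{w\})$ satisfies $\operatorname{diam}f^n(V_w)\le Ce^{-\chi n}$ for $n\ge0$;
- Lebesgue measure on the image is the push-forward of $J(s,w)\,ds\,dw$, where $C^{-1}\le J\le C$.

We use Pesin's stable manifold and absolute continuity theorems ([22]; see [3, Chapters 7 and 8]) in the following form.

- **(P)** For every $\chi>0$ there are countably many boxes of rate $\chi$ such that almost every $x$ with $S_\chi(x)\ne\{0\}$ lies on a plaque of one of them whose tangent space at $x$ is $S_\chi(x)$.

The plaques are the local strong stable manifolds of a small piece of a Pesin block, written as graphs over a common ball. The density $J$ is the Jacobian of the holonomy between parallel transversals. No assumption is made on the remaining exponents.

**Lemma 7.** *Let $0\le\chi<\infty$. There is a countable family of bounded Borel vector fields $Y$, each with an associated bounded function $q_Y$, such that:*

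1. *the span of the vectors $Y(x)$ contains $S_\chi(x)$ for almost every $x$;*
2. *$\operatorname{div}(\varphi Y)=q_Y\varphi$ in distributions for every $\varphi\in L^\infty(\mathcal B_\chi)$.*

*Proof.* Take a box of rate $\chi''>\chi'>\chi$. The set of $x$ such that $f^nx$ lies within $Ce^{-\chi''n}$ of a face of $\mathcal Q_{j_{\chi'}(n)}$ has measure $O(e^{-(\chi''-\chi')n})$. By the Borel–Cantelli lemma, for almost every $w$,
$$f^n(V_w)\text{ lies in a single cube of }\mathcal Q_{j_{\chi'}(n)}\text{ for all large }n.\tag{5}$$

For each $N$, the function $\varphi$ agrees almost everywhere with a Borel function of the sequence of cubes visited at times $n\ge N$. By (5) and Fubini's theorem, $\varphi(\Psi(s,w))$ is almost everywhere equal to a function of $w$ alone.

Fix $\zeta\in C_c^1(B)$ and $i\le k$. On the image of the box define
$$Y\circ\Psi=J^{-1}\zeta\,\partial_{s_i}\Psi,\qquad q_Y\circ\Psi=J^{-1}\partial_{s_i}\zeta,$$
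and extend both by zero. For smooth $\psi$, integration by parts in $s_i$ gives
$$\int\varphi\,Y\cdot\nabla\psi\,dx=\iint(\varphi\circ\Psi)\,\zeta\,\partial_{s_i}(\psi\circ\Psi)\,ds\,dw=-\int\varphi\,q_Y\psi\,dx.$$
This proves (2) of the lemma. To obtain the spanning property, use all the boxes given by (P) for rational $\chi''>\chi$, all indices $i$, and countably many cutoffs $\zeta$ with no common zero in $B$. ∎

Lemma 7 says that functions in $L^\infty(\mathcal B_\chi)$ can oscillate only in directions orthogonal to $S_\chi$. Wave vectors in those directions grow at rate at most $\chi$. The next proposition makes this precise.

**Proposition 8.** *Let $0\le a\le\chi\le\infty$, with $a$ finite. Let $G$ be an invariant set on which, almost everywhere, no Lyapunov exponent lies in $[-\chi,-a)$. If $\varphi\in L^2(\mathcal B_\chi)$ vanishes outside $G$, then*
$$\lim_{t\to\infty}\|(I-P_{e^{bt}})\varphi_t\|=0\qquad\text{for every }b>a.\tag{6}$$
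*Moreover, $\varphi$ is orthogonal to every datum with $\gamma>a$, and $\varphi\in L^2(\mathcal B_a)$.*

When $a=\chi$ we may take $G=\mathbb T^d$.

*Proof.* By truncation, it suffices to prove (6) for bounded real $\varphi$. Fix $a<c<b'<b$ and an integer $m\ge1$, to be chosen in Step 3. Let $Uv=v\circ f^{-m}$ and $D=-i\nabla$, and put
$$\ell_n(\xi)=\tfrac12\log\big(1+e^{-2cnm}|\xi|^2\big),\qquad K_n=U^{-1}\ell_{n+1}(D)U-\ell_n(D).$$

*Step 1: the operators $K_n$.* Uniformly in $n$, we have $|\ell_n(\xi)|\le C\langle\xi\rangle^{1/2}$ and $|\partial^\beta\ell_n(\xi)|\le C_\beta\langle\xi\rangle^{-|\beta|}$ for $|\beta|\ge1$. By the change of variables formula for pseudodifferential operators [14, §18.1], $K_n$ has symbol
$$\sigma_n(x,\xi)=\ell_n\big(e^{-cm}Df^m(x)^{-T}\xi\big)-\ell_n(\xi),$$
up to a remainder of order $-1/2$ that is bounded uniformly in $n$.

The derivative bounds show that the $\sigma_n$ are bounded in the class $S^0_{1,0}$. Thus the symmetric operators $K_n$ are uniformly bounded on $L^2$. They converge strongly to zero, since they do so on smooth functions. Also, for $\xi\ne0$,
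$$\sigma_n(x,\xi)\le p(x,\xi):=\Big(\log\frac{|Df^m(x)^{-T}\xi|}{|\xi|}-cm\Big)^+.\tag{7}$$

*Step 2: the directions of oscillation.* Let $p^*(x)$ be the maximum of $p(x,\xi)$ over unit vectors $\xi\perp S_\chi(x)$. We claim that
$$\limsup_{n\to\infty}\langle K_n\varphi_{nm},\varphi_{nm}\rangle\le4\|\varphi\|_\infty^2\int_Gp^*\,dx.\tag{8}$$

Pass to a subsequence that attains the upper limit and along which $\varphi_{nm}$ converges weakly to some $\psi$. The functions $v_n=\varphi_{nm}-\psi$ are $\mathcal B_\chi$-measurable, vanish outside $G$, and are bounded by $2\|\varphi\|_\infty$. Since $K_n\psi\to0$, we may replace $\varphi_{nm}$ by $v_n$ in (8).

Along a further subsequence, $v_n$ has an H-measure [13, 26]. This is a measure $\mu\ge0$ on $\mathbb T^d\times\mathbb S^{d-1}$ such that $\langle Tv_n,v_n\rangle\to\int\tau\,d\mu$ for every classical pseudodifferential operator $T$ of order zero with principal symbol $\tau$. Its marginal in $x$ is the weak limit of $v_n^2\,dx$, so it is at most $4\|\varphi\|_\infty^2\mathbf 1_G\,dx$.

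Suppose $\chi<\infty$, and let $Y$ be one of the fields of Lemma 7. By compactness of $(1-\Delta)^{-1/2}$,
$$(1-\Delta)^{-1/2}\operatorname{div}(v_nY)=(1-\Delta)^{-1/2}(q_Yv_n)\to0\quad\text{in }L^2.$$
For every smooth field $Y'$ it follows that
$$\int|\xi\cdot Y'|^2d\mu=\lim_n\big\|(1-\Delta)^{-1/2}\operatorname{div}\big(v_n(Y'-Y)\big)\big\|^2\le4\|\varphi\|_\infty^2\|Y'-Y\|^2.$$
Let $Y'\to Y$ in $L^2$. The bound on the marginal gives $\int|\xi\cdot Y|^2d\mu=0$. Hence $\mu$ is concentrated on $\{\xi\perp S_\chi(x)\}$. This conclusion is trivial when $\chi=\infty$.

Let $\tilde p\ge p$ be smooth and homogeneous of degree zero in $\xi$. We have $v_n\to0$ in $H^{-1/2}$. By (7) and the sharp Gårding inequality [14, §18.1], whose constant is uniform on bounded subsets of $S^0_{1,0}$,
$$\limsup_n\langle K_nv_n,v_n\rangle\le\int\tilde p\,d\mu.$$
Letting $\tilde p\to p$ uniformly proves (8).

*Step 3: summation in time.* Covectors annihilating $S_\chi(x)$ are dual to the Oseledets spaces with exponent at least $-\chi$. On $G$ these exponents are at least $-a$. By Oseledets' theorem, for almost every $x\in G$,
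$$\lim_{m\to\infty}\tfrac1m\log\big\|Df^m(x)^{-T}|_{S_\chi(x)^\perp}\big\|\le a<c.$$
Dominated convergence gives $\int_Gp^*=o(m)$. Given $\eta>0$, we fix $m$ so that the right side of (8) is at most $\eta m$.

The operators $B_n=\sum_{k<n}U^{-k}K_kU^k$ then satisfy
$$\|B_n\|\le C_mn,\qquad\limsup_n\tfrac1n\langle B_n\varphi,\varphi\rangle\le\eta m.$$
On smooth functions the sum telescopes to $B_n=U^{-n}\ell_n(D)U^n-\ell_0(D)$. Take a smooth $\varphi'$ with $\|\varphi-\varphi'\|\le\theta\le1$. Then
$$\limsup_n\tfrac1n\langle\ell_n(D)\varphi'_{nm},\varphi'_{nm}\rangle\le\eta m+C_m\theta(2\|\varphi\|+1).$$

We have $\ell_n\ge0$ everywhere, and $\ell_n(\xi)\ge(b'-c)nm$ for $|\xi|>e^{b'nm}$. Applying Chebyshev's inequality and letting $\theta\to0$, we get
$$\limsup_n\|(I-P_{e^{b'nm}})\varphi_{nm}\|^2\le\frac{\eta}{b'-c}.$$
For $nm\le t\le(n+1)m$, the evolution from time $nm$ to time $t$ is bounded on $H^1$ by a constant $C'_m$. Hence
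$$\|(I-P_{e^{bt}})\varphi_t\|\le\|(I-P_{e^{b'nm}})\varphi_{nm}\|+2C'_me^{(b'-b)nm}\|\varphi\|.$$
Since $\eta$ is arbitrary, (6) follows.

*Step 4: orthogonality.* Suppose $\gamma(\rho)>b>a$. By (6),
$$|\langle\rho,\varphi\rangle|=|\langle\rho_t,\varphi_t\rangle|\le e^{bt}\|\rho_t\|_{\dot H^{-1}}\|\varphi\|+\|\rho\|\,\|(I-P_{e^{bt}})\varphi_t\|\to0.$$
By Lemma 6, $\varphi$ is orthogonal to $\ker E_a$. That is, $\varphi\in L^2(\mathcal B_a)$. ∎

## 3. The spectrum of mixing rates

Let $-\lambda(x)\le0$ be the smallest Lyapunov exponent at $x$, and put $\lambda_*=\operatorname{ess\,sup}\lambda$. Proposition 8, with $a=\lambda_*$ and $\chi=\infty$, shows that $E_{\lambda_*}=I$. Set $E_\chi=0$ for $\chi<0$. Then $(E_\chi)$ is the spectral resolution of the bounded self-adjoint operator
$$\Lambda=\int_{[0,\lambda_*]}\chi\,dE_\chi.$$

**Theorem 9.** *Let $u$ be smooth, divergence-free and time-periodic.*

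**(i)** *For every $\rho\in L^2$, and every $\chi>0$ that is not an eigenvalue of $\Lambda$,*
$$\lim_{t\to\infty}\|P_{e^{\chi t}}\rho_t-(E_\chi\rho)_t\|=0.$$
*The same holds with $A_{\lfloor\chi t/\log2\rfloor}$ in place of $P_{e^{\chi t}}$. In particular, the measures*
$$\sum_{k\in\mathbb Z^d}|\hat\rho_t(k)|^2\,\delta_{t^{-1}\log^+|2\pi k|}$$
*converge weakly to the spectral measure $d\|E_\chi\rho\|^2$.*

**(ii)** *For every $\chi\ge0$, the $L^2$ closure of $\{\rho:\gamma(\rho)>\chi\}$ is $\ker E_\chi$.*

**(iii)** $\ker\Lambda=L^2(\Pi)$.

**(iv)** $\sup_{\rho\ne0}\gamma(\rho)=\|\Lambda\|=\lambda_*$.

**(v)** *If $f$ is ergodic, every nonzero point of the spectrum of $\Lambda$ is the absolute value of a negative Lyapunov exponent. If $d=2$, whether or not $f$ is ergodic,*
$$\Lambda\rho=\lambda(x)\big(\rho-\mathbb E[\rho|\Pi]\big).$$

*Proof.* (ii) One inclusion is Lemma 6. The other is Proposition 8 with $a=\chi$.

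(i) For $0<\theta<\chi$, write
$$\rho=(I-E_\chi)\rho+(E_\chi-E_{\chi-\theta})\rho+E_{\chi-\theta}\rho.$$
By Lemma 6 and the bound $\|P_Rv\|\le R\|v\|_{\dot H^{-1}}$, the projection $P_{e^{\chi t}}$ of the evolution of the first term tends to zero. By (6), the projection $I-P_{e^{\chi t}}$ of the evolution of the last term tends to zero. The middle term tends to zero with $\theta$, because $\chi$ is not an eigenvalue.

The statement for cubes follows from (4), by applying what we just proved at rates slightly below and slightly above $\chi$. Taking norms gives convergence of the distribution functions at all but countably many $\chi$. Since $E_{\lambda_*}=I$, this is weak convergence.

(iii) Fix $\chi>0$ and let $\mathcal G=\mathcal F_0^\chi$. Then $f^{-N}\mathcal G\subset\mathcal F_N^\chi\subset\mathcal G$, and $f^n\mathcal G$ contains $\mathcal Q_{j_\chi(n)}$. By (R2), $\Pi\subset\mathcal T^\chi$. Hence $\Pi\subset\mathcal B_0$.

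Conversely, let $\varphi\in L^2(\mathcal B_0)$ satisfy $\mathbb E[\varphi|\Pi]=0$, and let $\delta>0$. By Theorem 4 there are times $t_j\in[j,(C+2)j]$ with $\|A_j\varphi_{t_j}\|\le\delta$. Apply (6) with $a=\chi=0$ and $b<\log2/(C+2)$. Together with (4), this gives $\|(I-A_j)\varphi_{t_j}\|\to0$. Thus $\|\varphi\|\le\delta$ for every $\delta$, and $\varphi=0$.

(iv) In view of (ii), it remains to show that $E_\chi\ne I$ for $0\le\chi<\lambda_*$. For such $\chi$, Lemma 7 provides a field $Y$ that is nonzero on a set of positive measure. If $E_\chi=I$, then $\operatorname{div}(\varphi Y)=q_Y\varphi$ for every smooth $\varphi$, including $\varphi=1$. This forces $Y\cdot\nabla\varphi=0$ for every smooth $\varphi$, a contradiction.

(v) If $f$ is ergodic and has no exponent in $[-\chi,-a)$, Proposition 8 gives $E_\chi=E_a$. This proves the first assertion.

If $d=2$, the exponents are $\pm\lambda(x)$, and $\lambda$ is invariant, hence $\Pi$-measurable. Proposition 8 gives
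$$\mathbf 1_{\{\lambda\le\chi\}}\rho\in L^2(\mathcal B_\chi),\qquad\mathbf 1_{\{\lambda>\chi\}}E_\chi\rho\in L^2(\mathcal B_0).$$
For the first inclusion we use that $\{\lambda\le\chi\}$ carries no exponent below $-\chi$. For the second we use that $\{\lambda>\chi\}$ carries none in $[-\chi,0)$. Therefore $E_\chi=\mathbf 1_{\{\lambda\le\chi\}}+\mathbf 1_{\{\lambda>\chi\}}E_0$, which by (iii) is the stated formula. ∎

Parts (i)–(iii) give the following criteria.

**Corollary 10.** *A smooth time-periodic flow admits a nonzero datum with exponentially decaying functional mixing scale if and only if it has positive entropy. Moreover, the following are equivalent:*

1. *the period map has the Kolmogorov property;*
2. *the data with $\gamma>0$ are dense among the $L^2$ data of zero average;*
3. *$\varepsilon_\delta(t)$ decays exponentially for every $L^2$ datum of zero average and every $\delta>0$.*

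**Remark 11.** Let $\bar\chi$ be the largest point in the support of the spectral measure of a nonconstant datum $\rho$. Part (i) gives
$$\liminf_{t\to\infty}\tfrac1t\log\|\rho_t\|_{\dot H^s}\ge s\bar\chi\qquad\text{for all }s>0.$$
The exponential growth of all fractional Sobolev norms, obtained in [1] for a specially built solution, therefore holds for every datum outside $L^2(\Pi)$.

**Remark 12.** At integer times the proofs apply to any smooth volume-preserving diffeomorphism of $\mathbb T^d$. For example, the recently announced positivity of the entropy of the standard map [21, 25] implies that this map has exponentially mixed data for every large parameter.

## 4. Data with two values and a smooth planar example

We now return to the geometric mixing scale, which involves every ball and requires data with values $\pm1$.

**Theorem 13.** *Let $u$ be smooth, divergence-free and time-periodic, and let $\chi>0$. Suppose that $\rho$ takes the values $\pm1$ and that $E_\chi\rho=0$. For every $\eta>0$ there is a datum $\sigma$ with values $\pm1$ such that $|\{\sigma\ne\rho\}|<\eta$, and both the functional and the geometric mixing scale of $\sigma_t$ are $O(e^{-\chi t})$. This holds for every $\kappa<1/2$.*

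*Proof.* Since $\mathcal T^\chi\subset\mathcal B_\chi$, we can choose $N$ such that $h=\mathbb E[\rho|\mathcal F_N^\chi]$ satisfies $\|h\|_{L^1}<\eta$.

We first show that the conditional measures on the fibres of $\mathcal F_N^\chi$ have no atoms. Let $G=\{S_\chi=\{0\}\}$. By Proposition 8, $\mathbf 1_G\rho\in L^2(\mathcal B_\chi)$, and so $|G|=\langle\rho,\mathbf 1_G\rho\rangle=0$. By (P), countably many boxes of rate greater than $\chi$ therefore cover almost all of the torus.

If atoms occurred with positive probability, some set $Z$ of positive measure would meet each fibre in at most one point [23]. Remove from $Z$ the null set of points whose orbit meets a dyadic face. By Fubini's theorem, there is a plaque $V_w$ that meets $Z$ in a set of positive $k$-dimensional measure and satisfies (5) with $\chi'=\chi$.

Choose a non-isolated point $x$ of $Z\cap V_w$. All points of $V_w$ close enough to $x$ visit the same cubes as $x$ at every time $n\ge N$. For large $n$ this follows from (5), and for the remaining $n$ from continuity. So $Z$ meets the fibre of $x$ more than once, a contradiction.

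The conditional measures remain non-atomic if we also condition on $\rho$. By Rokhlin's classification of measurable partitions [23], there is a function $\omega$, uniformly distributed on $[0,1]$, that is independent of $\mathcal F_N^\chi$ and $\rho$ jointly. Define $\sigma$ by changing the sign of $\rho$ on the set
$$\Big\{\rho=\operatorname{sign}h,\ \ \omega<\frac{|h|}{1+|h|}\Big\}.$$
This set has conditional measure $|h|/2$. Hence $|\{\sigma\ne\rho\}|<\eta$ and $\mathbb E[\sigma|\mathcal F_N^\chi]=0$.

Lemma 6 gives the functional estimate. For the geometric one, let $n\ge N$ and $s\in[0,1]$. The sets $\Phi_s(Q)$, $Q\in\mathcal Q_{j_\chi(n)}$, tile the torus and have diameter at most $Ce^{-\chi n}$. Exactly half of each lies in $\{\sigma_{n+s}=1\}$. In a ball of radius $Me^{-\chi n}$, the tiles meeting the boundary occupy a fraction $O(1/M)$ of the volume. It suffices to take $M$ large in terms of $\kappa$. ∎

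Katok [17] constructed a $C^\infty$ area-preserving Bernoulli diffeomorphism $f$ of $\mathbb T^2$. It is obtained by transplanting a diffeomorphism of the disc that is the identity on the boundary. It is therefore homotopic, and hence smoothly isotopic, to the identity. By Moser's theorem [20] the isotopy can be chosen area-preserving, and we may take it constant near its endpoints. Its velocity then extends to a smooth time-periodic divergence-free field.

A Bernoulli map is ergodic and has trivial Pinsker $\sigma$-algebra. By Theorem 9, $\Lambda$ acts on data of zero average as multiplication by a constant $\lambda>0$. Theorems 9 and 13 now give the following.

**Theorem 14.** *There are a time-periodic divergence-free field $u\in C^\infty(\mathbb R\times\mathbb T^2)$ and a number $\lambda>0$ such that:*

**(i)** *for every nonzero $\rho\in L^2$ of zero average and every $0<\delta<\|\rho\|$,*
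$$\varepsilon_\delta(t)=e^{-(\lambda+o(1))t};$$

**(ii)** *for every $0<\chi<\lambda$, any set of area $1/2$ can be changed on a set of arbitrarily small measure so that both mixing scales of the corresponding $\pm1$ datum are $O(e^{-\chi t})$;*

**(iii)** *no nonzero datum has mixing rate greater than $\lambda$.*
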